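\documentclass[a4paper,11pt]{amsart}
\usepackage{amsmath,amssymb,amsthm,mathrsfs}
\usepackage[T1]{fontenc}
\usepackage{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}

\newcommand{\Bic}{\mathscr{B}(\Phi^+)}
\newcommand{\cH}{\mathcal{H}}
\newcommand{\cB}{\mathcal{B}}
\newcommand{\cC}{\mathcal{C}}
\newcommand{\cM}{\mathcal{M}}
\newcommand{\cS}{\mathcal{S}}
\newcommand{\cT}{\mathcal{T}}
\newcommand{\cU}{\mathcal{U}}
\newcommand{\cK}{\mathcal{K}}
\newcommand{\LL}{\mathbb{L}}
\newcommand{\Lup}[1]{\mathbb{L}^{\uparrow}_{#1}}
\newcommand{\Ldn}[1]{\mathbb{L}^{\downarrow}_{#1}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\bs}{{\boldsymbol s}}
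\newcommand{\bt}{{\boldsymbol t}}
\newcommand{\Br}{\mathrm{Br}_W}
\newcommand{\inn}{\mathrm{in}}
\newcommand{\out}{\mathrm{out}}
\newcommand{\hN}{\widehat{N}}
\newcommand{\udim}{\operatorname{\underline{dim}}}
\DeclareMathOperator{\soc}{soc}
\DeclareMathOperator{\cl}{cl}
\DeclareMathOperator{\im}{im}
\DeclareMathOperator{\coker}{coker}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\Ext}{Ext}

\title[Biclosed sets and linear Mikado braids]{Biclosed sets, torsion classes and linearity of all Mikado braids}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We prove Dyer's conjecture that, in the Hecke algebra of any Coxeter system of finite rank, the standard basis twisted by an arbitrary biclosed set of roots has nonnegative coefficients in the Kazhdan--Lusztig basis. We deduce it from the linearity of the minimal Rouquier complex of every Mikado braid, which was conjectured by Gobet. The main step is a proof of another conjecture of Dyer: every biclosed set is an initial section of a reflection order. The same argument shows that the biclosed sets form a complete lattice. It rests on an action of the Coxeter group on a lattice of torsion classes of preprojective modules in a fusion category.
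\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

Throughout, $(W,S)$ denotes a Coxeter system of finite rank, $\Phi^+$ its set of positive roots and $\cH$ its Iwahori--Hecke algebra over $\Z[v^{\pm1}]$. Besides the standard basis $\{T_w\}$, this algebra has the two bases $\{C_w\}$ and $\{C'_w\}$ of Kazhdan and Lusztig \cite{KL}. Using Soergel's bimodules \cite{S}, Elias and Williamson \cite{EW} proved that each $C'_w$ expands positively in the $T_x$, and that each $T_x$ expands positively in the $C_w$.

Both properties have twisted versions. A set $A\subseteq\Phi^+$ is \emph{closed} if it contains every root which is a positive combination of two of its elements, and \emph{biclosed} if $\Phi^+\setminus A$ is closed as well. Given a biclosed set $A$ and $x\in W$, Dyer \cite{Dyernil} lifts $x$ to an element $x_A$ of the Artin--Tits group, by inverting those letters of a reduced expression whose roots lie in $A$. These lifts are the \emph{Mikado braids} \cite{DG,G}. For fixed $A$ their images $T_{x,A}$ form a basis of $\cH$, and one asks whether
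\begin{align}
C'_w&\in\sum_{x\in W}\Z_{\geq0}[v^{\pm1}]\,T_{x,A}\quad\text{for all }w\in W,\label{p1}\\
T_{x,A}&\in\sum_{w\in W}\Z_{\geq0}[v^{\pm1}]\,C_w\quad\text{for all }x\in W.\label{p2}
\end{align}
For finite Weyl groups this goes back to Dyer and Lehrer \cite{DL}. Gobet \cite{G} proved \eqref{p1} for every $W$ and $A$. He proved \eqref{p2} when $A$ or its complement is finite, that is, for the elements $T_xT_y^{-1}$ and $T_x^{-1}T_y$, by showing that their Rouquier complexes are linear. His argument needs the braid to be a product of one positive and one negative factor, which fails for general Mikado braids \cite[Example 3.6]{G}. The general case of \eqref{p2} is a conjecture of Dyer \cite[Conjecture 6.9]{G}. We prove it (Theorem \ref{thm:pos}):

\begin{theorem}[Inverse positivity]\label{thm:A}
Property \eqref{p2} holds for every biclosed set $A\subseteq\Phi^+$.
\end{theorem}

The coefficients in \eqref{p2} are multiplicities of indecomposable Soergel bimodules $B_z$. This follows from the next result (Theorem \ref{thm:lin}), which is \cite[Conjecture 6.10]{G}.

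\begin{theorem}[Linearity]\label{thm:B}
Let $x\in W$ and let $A$ be biclosed. Every indecomposable summand in homological degree $i$ of the minimal Rouquier complex of $x_A$ has the form $B_z(i)$, with $z\leq x$ and $i\equiv\ell(x)-\ell(z)\pmod 2$. Exactly one summand has $z=x$, and it lies in degree $0$.
\end{theorem}

The idea is to pass from the positive lift of $x$ to the negative one by inverting one letter at a time, in such a way that $x_A$ is met on the way and that deleting the current letter always gives a Mikado braid. This can be done if $A$ is an initial section of a reflection order. Dyer conjectured that all biclosed sets are of this form, and also that they form a lattice under inclusion \cite[\S2.2, \S2.5]{Dyerweak}. Most of the paper is devoted to proving these two conjectures (Theorem \ref{thm:dyer}):

\begin{theorem}\label{thm:C}
Every chain of biclosed sets consists of initial sections of a single reflection order. The biclosed sets form a complete lattice, in which the join of a family is the smallest closed set containing its union.
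\end{theorem}

For finite $W$ this is classical. The lattice property was proved in affine type by Barkley and Speyer \cite{BS}. Recently Barkley, Defant, Hersh, McCammond, McConville and Speyer \cite{Rank3} obtained the lattice property and Dyer's conjecture on chains in rank three, by showing that a biclosed set is then weakly separated from its complement by a hyperplane. Such a separation need not exist in higher rank.

We use torsion classes in place of hyperplanes. In Section \ref{sec:tors} we let $W$ act on a complete lattice $\LL$ of torsion classes of modules over a preprojective algebra. In Section \ref{sec:inv} this action is used to attach an inversion set $N(\cT)\subseteq\Phi^+$ to each $\cT\in\LL$. Maximal chains in $\LL$ give reflection orders, and the inversion set of a join is the closure of the union of the inversion sets. The latter fact implies that every biclosed set has the form $N(\cT)$. Section \ref{sec:lin} contains the proofs of Theorems \ref{thm:A} and \ref{thm:B}.

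Several ingredients come from earlier work. In Dynkin type, Mizuno \cite{Miz} identified the weak order with the lattice of torsion classes of the preprojective algebra. Dana, Speyer and Thomas \cite{DST} studied infinite types, where they built the real bricks by reflection functors and related them to Reading's shards; they raised the question of attaching a biclosed set to a torsion pair \cite[Remark 6.10]{DST}. Our treatment of cover relations is modelled on the brick labelling of \cite{BCZ,DIRRT}. The reflection functors are those of Baumann and Kamnitzer \cite{BK}. Working inside a fusion category in order to reach all Coxeter groups is an idea of Heng and Licata \cite{Heng,HL}. We prove the facts that we need about modules, reflection functors and their effect on torsion classes.

\section{Biclosed sets and reflection orders}

This section fixes the notation for root systems and records two elementary lemmas. General references are \cite{BB,Humph}.

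\subsection{Roots and lines}
Let $m_{st}$ be the order of $st$. The real vector space with basis $\{\alpha_s\}_{s\in S}$ carries the $W$-invariant form $(\alpha_s,\alpha_t)=-\cos(\pi/m_{st})$, where $\pi/\infty=0$. We write $\Phi=\Phi^+\sqcup-\Phi^+$ for the root system, $s_\beta$ for the reflection in $\beta\in\Phi$, $\ell$ for the length function and $\leq$ for the Bruhat order. If $s_1\cdots s_k$ is a reduced expression of $w$, then the \emph{inversion set} $N(w):=\Phi^+\cap w(-\Phi^+)$ consists of the $k$ distinct roots $s_1\cdots s_{j-1}\alpha_{s_j}$. The \emph{height} of $\beta=\sum c_s\alpha_s\in\Phi^+$ is $\sum c_s$. It is at least $1$, because $1=(\beta,\beta)\leq\sum c_s^2$.

A \emph{line} is the intersection $L$ of $\Phi^+$ with a plane spanned by two roots. It is the positive system of a dihedral reflection subgroup \cite[Remark 3.2]{DyerBru}. Sweeping through the plane gives two mutually opposite \emph{natural orders} on $L$. In either of them $L$ reads $\gamma_1,\gamma_2,\dots,\gamma_2',\gamma_1'$, a list which is finite or is the disjoint union of the infinite sequences $(\gamma_j)$ and $(\gamma'_j)$. We call $\gamma_1,\gamma_1'$ the \emph{ends} of $L$, and the other roots \emph{interior}. The usual formulas for dihedral root systems give:
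\begin{itemize}
\item[(D1)] An interior root is $a\gamma_1+b\gamma_1'$ with $a,b\geq1$.
\item[(D2)] If $\beta$ is an end of $L$, then $s_\beta$ permutes $L\setminus\{\beta\}$, reversing its order.
\item[(D3)] If $\beta$ is interior, with neighbours $\beta^-$ and $\beta^+$, then $s_\beta\beta^-=-\beta^+$.
\item[(D4)] If $L$ is infinite, then $s_{\gamma_j}\gamma'_k=\gamma_{2j+k-1}$ and $s_{\gamma'_j}\gamma_k=\gamma'_{2j+k-1}$ for $j,k\geq1$.
\end{itemize}

\begin{lemma}\label{lem:gallery}
Every $\beta\in\Phi^+$ can be written as $s_1\cdots s_k\alpha_r$, with $s_j,r\in S$, so that each $\beta_j:=s_1\cdots s_{j-1}\alpha_{s_j}$ lies in $\Phi^+\setminus\{\beta\}$ and $\beta$ is interior to the line containing $\beta$ and $\beta_j$.
\end{lemma}

\begin{proof}
Take a palindromic reduced expression $s_1\cdots s_krs_k\cdots s_1$ of $s_\beta$. Then $\beta_1,\dots,\beta_k$ and $\beta=s_1\cdots s_k\alpha_r$ are distinct elements of $N(s_\beta)$. Thus $s_\beta\beta_j$ is negative, and (D2) shows that $\beta$ is not an end.
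\end{proof}

\subsection{Biclosed sets}
Let $\Bic$ be the set of biclosed subsets of $\Phi^+$, and let $\cl(A)$ be the smallest closed set containing $A$. A set is biclosed exactly when it meets each line in an initial segment of one of the natural orders. A \emph{reflection order} \cite{Dyershell} is a total order on $\Phi^+$ which induces a natural order on each line. Its \emph{initial sections} are its downward closed subsets, and they are biclosed.

For $A\subseteq\Phi^+$ put $\widehat A:=A\cup-(\Phi^+\setminus A)$. This set contains exactly one root from each pair $\pm\beta$. Since $\widehat A\setminus\widehat B=(A\setminus B)\cup-(B\setminus A)$, we have
\begin{equation}\label{eq:incl}
B\subseteq A\iff\widehat A\setminus\widehat B\subseteq\Phi^+.
\end{equation}
Define an action of $W$ on subsets of $\Phi^+$ by $\widehat{w\cdot A}=w\widehat A$. It preserves $\Bic$. Indeed, $s\in S$ permutes the lines not containing $\alpha_s$ together with their natural orders, and (D2) takes care of the lines containing $\alpha_s$.

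\begin{lemma}\label{lem:flip}
Let $B$ and $B\sqcup\{\beta\}$ both be biclosed.
\begin{enumerate}
\item If $L$ is a line containing $\beta$, then $B\cap L$ is the set of roots preceding $\beta$ in one of the two natural orders of $L$.
\item If $\gamma\in\Phi\setminus\{\pm\beta\}$, then $\gamma\in\widehat B$ if and only if $s_\beta\gamma\in\widehat B$.
\end{enumerate}
\end{lemma}

\begin{proof}
Both $B\cap L$ and $(B\cap L)\sqcup\{\beta\}$ are initial segments of natural orders, which gives (1). Hence, in the plane spanned by $\beta$ and $\gamma$, the roots in $\widehat B\setminus\{-\beta\}$ are those of an open half-plane bounded by $\R\beta$. This half-plane is stable under $s_\beta$.
\end{proof}

\section{An action of the Coxeter group on torsion classes}\label{sec:tors}

Our purpose here is to construct a complete lattice $\LL$ and an action of $W$ on its underlying set.

\subsection{Preprojective modules in a fusion category}
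A fusion category is a semisimple rigid monoidal $\mathbb C$-linear abelian category, with objects of finite length, finitely many isomorphism classes of simple objects and a simple unit $\mathbf 1$. Its Frobenius--Perron dimension $d$ is additive, multiplicative and positive on nonzero objects. For $3\leq m<\infty$, the Verlinde category of $\mathfrak{sl}_2$ at level $m-2$ is a fusion category containing a self-dual object of dimension $2\cos(\pi/m)$. See \cite[\S\S3.3, 4.5, 4.6, 8.18]{EGNO}.

Taking a Deligne product of such categories, we obtain a fusion category $\cC$ and self-dual objects $X_{st}=X_{ts}$, for $s\neq t$ in $S$, with
$$d(X_{st})=2\cos(\pi/m_{st}).$$
Here $X_{st}=0$ if $m_{st}=2$, and $X_{st}=\mathbf 1\oplus\mathbf 1$ if $m_{st}=\infty$. We suppress associativity constraints. For each unordered pair $\{s,t\}$, with $X=X_{st}$, fix maps $\mathrm{coev}:\mathbf 1\to X\otimes X$ and $\mathrm{ev}:X\otimes X\to\mathbf 1$ satisfying the two zigzag identities. They give a bijection $a\mapsto a^\vee$ from $\Hom(X\otimes Y,Z)$ to $\Hom(Y,X\otimes Z)$, with
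$$a^\vee=(1\otimes a)(\mathrm{coev}\otimes1),\qquad a=(\mathrm{ev}\otimes1)(1\otimes a^\vee).$$

\begin{definition}
A \emph{module} $M$ consists of objects $M_s\in\cC$ for $s\in S$ and maps $a_{st}:X_{st}\otimes M_t\to M_s$ for $s\neq t$, such that $\sum_{t\neq s}a_{st}a_{ts}^\vee=0$ for every $s$. A morphism of modules is a family of maps in $\cC$ commuting with the $a_{st}$. The \emph{dimension vector} of $M$ is $\udim M:=\sum_sd(M_s)\alpha_s$.
\end{definition}

Modules form an abelian category $\cM$ in which every object has finite length. The category $\cC$ acts on it on the right by $(M\otimes Y)_s=M_s\otimes Y$.

Fix $s\in S$ and put $\widetilde M_s:=\bigoplus_{t\neq s}X_{st}\otimes M_t$. The structure maps involving $s$ amount to two maps
$$M_s\xrightarrow{\ \out_s=(a_{ts}^\vee)_t\ }\widetilde M_s\xrightarrow{\ \inn_s=(a_{st})_t\ }M_s,$$
and the relation at $s$ reads $\inn_s\out_s=0$. Let $\varphi_s:=\out_s\inn_s$, an endomorphism of $\widetilde M_s$. The contribution of $s$ to the relation at $t\neq s$ is
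$$a_{ts}a_{st}^\vee=(\mathrm{ev}\otimes1)\bigl(1\otimes(a_{ts}^\vee a_{st})\bigr)(\mathrm{coev}\otimes1),$$
and $a_{ts}^\vee a_{st}$ is a diagonal entry of $\varphi_s$. \emph{We therefore still have a module if we replace $(M_s,\inn_s,\out_s)$ by any triple which satisfies the relation at $s$ and has the same $\varphi_s$.}

Let $\cS_s\simeq\cC$ be the full subcategory of modules vanishing at every $t\neq s$. The largest submodule of $M$ lying in $\cS_s$ is $\soc_sM:=\ker\out_s$. Put
\begin{align*}
\cM_s^+&:=\{M\mid\inn_s\text{ is an epimorphism}\}=\{M\mid\Hom(M,\cS_s)=0\},\\
\cM_s^-&:=\{M\mid\out_s\text{ is a monomorphism}\}=\{M\mid\Hom(\cS_s,M)=0\}.
\end{align*}
Both classes are closed under extensions, the first under quotients and the second under submodules. For every module $Q$ we have $Q/\soc_sQ\in\cM_s^-$.

\subsection{Reflection functors}
Following \cite{BK}, for $M\in\cM_s^+$ we define $\Sigma_sM\in\cM_s^-$ by replacing $M_s$ with $\ker\inn_s$. The new $\out_s$ is the inclusion, and the new $\inn_s$ is induced by $\varphi_s$. For $M\in\cM_s^-$ we define $\Sigma_s^{-1}M\in\cM_s^+$ by replacing $M_s$ with $\coker\out_s$. Now the new $\inn_s$ is the projection, and the new $\out_s$ is induced by $\varphi_s$. Images of classes of modules are always understood up to isomorphism.

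\begin{lemma}\label{lem:refl}
\begin{enumerate}
\item The functors $\Sigma_s$ and $\Sigma_s^{-1}$ are mutually inverse equivalences between $\cM_s^+$ and $\cM_s^-$. They commute with the action of $\cC$ and preserve short exact sequences, hence also $\Ext^1$. Moreover $\udim\Sigma_s^{\pm1}M=s(\udim M)$.
\item For every module $Q$ there is a morphism $\Sigma_s^{-1}(Q/\soc_sQ)\to Q$ whose kernel and cokernel lie in $\cS_s$.
\item Every $M\in\cM_s^+$ fits into an exact sequence $0\to M\to E\to Y\to0$ with $Y\in\cS_s$ and $\Ext^1(\cS_s,E)=0$. For every such sequence, $E/\soc_sE\cong\Sigma_sM$.
\end{enumerate}
\end{lemma}

\begin{proof}
(1) An object of either category is given by its part away from $s$, the map $\varphi_s$, and a subobject $K\subseteq\widetilde M_s$ with $\im\varphi_s\subseteq K\subseteq\ker\varphi_s$. Its component at $s$ is $\widetilde M_s/K$ in $\cM_s^+$ and $K$ in $\cM_s^-$. This gives the equivalence, which clearly commutes with $\cC$. Exactness follows from the snake lemma. Finally, $d(K)+d(\widetilde M_s/K)=\sum_{t\neq s}2\cos(\pi/m_{st})d(M_t)$, which is the formula for dimension vectors.

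(2) Take the identity away from $s$, and at $s$ the map $\coker\out_s\to Q_s$ induced by $\inn_s$.

(3) Consider an extension $0\to Q\to E\to Y\to0$ with $Y\in\cS_s$, and split $E_s=Q_s\oplus Y$ in $\cC$. Then $\inn_s^E=(\inn_s^Q,0)$ and $\out_s^E=(\out_s^Q,f)$ for a map $f:Y\to\ker\inn_s^Q$. Every such $f$ defines an extension, since $\varphi_s$ is unchanged. The extension splits exactly when $f$ factors through $\out_s^Q$. Hence
$$\Ext^1(\cS_s,Q)=0\iff\im\out_s^Q=\ker\inn_s^Q.$$
Now let $E$ be such an extension of $Q=M$, and put $K=\ker\inn_s^M=\ker\inn_s^E$. By the criterion, $\Ext^1(\cS_s,E)=0$ if and only if $\im\out_s^E=K$. This holds for $f=\mathrm{id}_K$. Whenever it holds, $E/\soc_sE$ and $\Sigma_sM$ are the objects of $\cM_s^-$ given by the same $\varphi_s$ and $K$.
\end{proof}

\subsection{Mutation of torsion classes}
A \emph{torsion class} is a class $\cT\subseteq\cM$ containing $0$ and closed under quotients and extensions. Put $\cT^\perp:=\{M\mid\Hom(\cT,M)=0\}$. Every module has a unique submodule in $\cT$ with quotient in $\cT^\perp$; we call the resulting exact sequence its \emph{torsion sequence}. Conversely, suppose that $\cT$ and $\mathcal F$ are closed under isomorphism, that $\Hom(\cT,\mathcal F)=0$, and that every module has a submodule in $\cT$ with quotient in $\mathcal F$. Then $\cT$ is a torsion class and $\mathcal F=\cT^\perp$.

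Let $\LL$ be the set of torsion classes stable under the action of $\cC$, ordered by inclusion. Both adjoints of $-\otimes Y$ are given by duals of $Y$, so $\cT$ is stable if and only if $\cT^\perp$ is. Thus $\LL$ is a complete lattice, with
\begin{equation}\label{eq:join}
\bigwedge_i\cT_i=\bigcap_i\cT_i,\qquad\Bigl(\bigvee_i\cT_i\Bigr)^\perp=\bigcap_i\cT_i^\perp.
\end{equation}
If $\cT\in\LL$ contains a nonzero $Y\in\cS_s$, then it contains every $Z\in\cS_s$, as a summand of $Y\otimes Y^*\otimes Z$. Otherwise $\cS_s\subseteq\cT^\perp$. So for each $s$, the lattice $\LL$ is the disjoint union of the two intervals
$$\Lup s:=\{\cT\mid\cS_s\subseteq\cT^\perp\}=[0,\cM_s^+],\qquad\Ldn s:=\{\cT\mid\cS_s\subseteq\cT\}=[\cS_s,\cM].$$

\begin{lemma}\label{lem:mut}
For $\cT\in\Lup s$ put $s\cT:=\{Q\mid Q/\soc_sQ\in\Sigma_s\cT\}$. Then $\cT\mapsto s\cT$ is an isomorphism of posets $\Lup s\to\Ldn s$, and
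$$(s\cT)^\perp=\Sigma_s(\cT^\perp\cap\cM_s^+).$$
\end{lemma}

\begin{proof}
A map from $Q$ to an object of $\cM_s^-$ factors through $Q/\soc_sQ$. As $\Sigma_s$ is fully faithful, there are no nonzero maps from $s\cT$ to $\Sigma_s(\cT^\perp\cap\cM_s^+)$. Given any $Q$, write $Q/\soc_sQ=\Sigma_sM$. The torsion sequence $0\to M'\to M\to M''\to0$ for $\cT$ lies in $\cM_s^+$. The preimage of $\Sigma_sM'$ in $Q$ belongs to $s\cT$ and has quotient $\Sigma_sM''$. So $s\cT$ is a torsion class with the stated orthogonal. It is stable under $\cC$ and contains $\cS_s$.

The dual argument uses the largest submodule lying in $\cM_s^+$ in place of $Q/\soc_sQ$. It shows that $\Sigma_s^{-1}(\cU\cap\cM_s^-)\in\Lup s$ for $\cU\in\Ldn s$. Both constructions preserve inclusions. They are mutually inverse, because $s\cT\cap\cM_s^-=\Sigma_s\cT$ and $\cU=\{Q\mid Q/\soc_sQ\in\cU\}$.
\end{proof}

We extend $s$ to an involution of the set $\LL$, using the inverse map on $\Ldn s$. For $\cT\subseteq\cU$ in $\LL$ put $\cK(\cT,\cU):=\cT^\perp\cap\cU$. This class is nonzero if $\cT\neq\cU$, as the torsion sequence of an object of $\cU\setminus\cT$ shows. Lemma \ref{lem:mut} gives
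\begin{equation}\label{eq:heart}
\cK(s\cT,s\cU)=\begin{cases}\Sigma_s\cK(\cT,\cU)&\text{if }\cT,\cU\in\Lup s,\\ \Sigma_s^{-1}\cK(\cT,\cU)&\text{if }\cT,\cU\in\Ldn s.\end{cases}
\end{equation}

\subsection{Braid relations}
In this subsection $s\neq t$ satisfy $m:=m_{st}<\infty$, and $(r_k)_{k\in\Z}$ is either of the two sequences alternating between $s$ and $t$. With $\theta=\pi/m$ we have
\begin{equation}\label{eq:dihedral}
r_k\cdots r_1\alpha_{r_0}=\frac{\sin((k+1)\theta)}{\sin\theta}\,\alpha_{r_k}+\frac{\sin(k\theta)}{\sin\theta}\,\alpha_{r_{k+1}}.
\end{equation}

\begin{lemma}\label{lem:rank2}
Let $0\neq Y\in\cS_{r_0}$. The module $Y_k:=\Sigma_{r_k}\cdots\Sigma_{r_1}Y$ is defined for $0\leq k\leq m-1$. For $k\geq1$ it has a nonzero submodule in $\cS_{r_{k+1}}$ with quotient in $\cS_{r_k}$. The functor $\Sigma_{r_{m-1}}\cdots\Sigma_{r_1}$ restricts to an equivalence $\cS_{r_0}\to\cS_{r_m}$.
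\end{lemma}

\begin{proof}
We may assume that $Y$ is simple. We show by induction that $Y_k$ is defined and has $\out_{r_{k+1}}=0$. This is clear for $k=0$. If it holds for $k$, then $Y_k$ is indecomposable and its dimension vector is $d(Y)$ times \eqref{eq:dihedral}. A complement to the image of $\inn_{r_{k+1}}$ is a direct summand of $Y_k$ lying in $\cS_{r_{k+1}}$. For $k\leq m-2$ we have $Y_k\notin\cS_{r_{k+1}}$ by \eqref{eq:dihedral}, so this summand is zero and $Y_{k+1}$ is defined. Since $\varphi_{r_{k+1}}=0$, the module $Y_{k+1}$ has $\inn_{r_{k+1}}=0$. It vanishes outside $\{s,t\}$, so this means $\out_{r_{k+2}}=0$.

Thus the component of $Y_k$ at $r_{k+1}$ is a submodule, which is nonzero for $1\leq k\leq m-1$ by \eqref{eq:dihedral}. The same formula gives $Y_{m-1}\in\cS_{r_m}$. The resulting functor $\cS_{r_0}\to\cS_{r_m}$ is fully faithful, so it is injective on isomorphism classes of simple objects. Both categories are semisimple with the same finite number of such classes, so it is an equivalence.
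\end{proof}

\begin{proposition}\label{prop:braid}
Let $\cT\in\LL$. Then $(st)^m\cT=\cT$. Moreover, $\cT\in\Ldn{r_0}$ if and only if $r_{m-1}\cdots r_1\cT\in\Ldn{r_m}$.
\end{proposition}

\begin{proof}
Define $\cT_k$ for $k\in\Z$ by $\cT_0=\cT$ and $\cT_k=r_k\cT_{k-1}$. Say that step $k$ is \emph{up} if $\cT_{k-1}\in\Lup{r_k}$, or equivalently $\cT_k\in\Ldn{r_k}$, and \emph{down} otherwise. It suffices to show that the sequence $(\cT_k)$ has period $2m$, and that steps $k$ and $k+m$ are always of opposite kinds. These claims are invariant under shifts of the indices. Reading the sequence backwards exchanges up and down.

(a) \emph{If steps $1,\dots,m$ are up, then step $m+1$ is down.} Indeed, $\cS_{r_1}\subseteq\cT_1$, so $\cT_m$ contains $\Sigma_{r_m}\cdots\Sigma_{r_2}\cS_{r_1}$. This is $\cS_{r_{m+1}}$ by Lemma \ref{lem:rank2}.

(b) \emph{If step $0$ is down and step $1$ is up, then steps $1,\dots,m$ are up.} Take $0\neq Y\in\cS_{r_0}\subseteq\cT_0^\perp$. If steps $1,\dots,k$ are up, where $1\leq k\leq m-1$, then $Y_k\in\cT_k^\perp$ by Lemma \ref{lem:mut}. As $Y_k$ has a nonzero submodule in $\cS_{r_{k+1}}$, step $k+1$ is up.

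By (a), applied in both directions, no $m+1$ consecutive steps are of the same kind. After a shift we may therefore assume that step $0$ is down and step $1$ is up. By (b), applied in both directions, steps $1,\dots,m$ are up and steps $1-m,\dots,0$ are down. By (a), each of $\cT_m$ and $\cT_{-m}$ contains both $\cS_s$ and $\cS_t$. Both claims now follow once we know that $\cT_m=\cT_{-m}$, and by symmetry it is enough to prove $\cT_m\subseteq\cT_{-m}$.

We have $\cT_{-1}=r_0\cT_0$ and $\cT_{-m}=r_{m-1}\cdots r_1\cT_{-1}$. The functor $\Psi:=\Sigma_{r_{m-1}}\cdots\Sigma_{r_1}$ is defined on $\cT_0$ and on $\cT_{-1}$. It maps $\cT_0$ into $\cT_{m-1}\subseteq\cM_{r_m}^+$, and $\cT_{-1}$ into $\cT_{-m}$. Let $M\in\cT_0$. Lemma \ref{lem:refl}(3) gives exact sequences
$$0\to M\to E\to Y\to0,\qquad0\to Y'\to E\to\Sigma_{r_0}M\to0,$$
with $Y,Y'\in\cS_{r_0}$ and $\Ext^1(\cS_{r_0},E)=0$. All terms other than $M$ lie in $\cT_{-1}$, so we may apply $\Psi$ to both sequences, and they remain exact. Since $\Psi\cS_{r_0}=\cS_{r_m}$, we get
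$$\Ext^1(\cS_{r_m},\Psi E)=0,\qquad\Hom(\cS_{r_m},\Psi\Sigma_{r_0}M)=0.$$
Lemma \ref{lem:refl}(3), applied to $\Psi M$, now gives
\begin{equation}\label{eq:braid}
\Sigma_{r_m}\Psi M\cong\Psi E/\soc_{r_m}\Psi E\cong\Psi\Sigma_{r_0}M\in\cT_{-m}.
\end{equation}

Apply the definition of mutation $m$ times, using the exactness of the reflection functors. We find that every object of $\cT_m$ has a finite filtration whose subquotients lie in $\Sigma_{r_m}\Psi\cT_0$ or in one of the classes $\Sigma_{r_m}\cdots\Sigma_{r_{j+1}}\cS_{r_j}$, for $1\leq j\leq m$. Subquotients of the first kind lie in $\cT_{-m}$ by \eqref{eq:braid}. Those of the second kind are extensions of objects of $\cS_s$ and $\cS_t$ by Lemma \ref{lem:rank2}, so they lie in $\cT_{-m}$ too.
\end{proof}

\begin{corollary}
The involutions $s\in S$ define an action of $W$ on the set $\LL$.
\end{corollary}

\section{Inversion sets of torsion classes}\label{sec:inv}

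In this section we construct a surjection from $\LL$ onto $\Bic$ and deduce Theorem \ref{thm:C}.

\subsection{Inversion sets}

\begin{lemma}\label{lem:wall}
Let $w\in W$ and $s,r\in S$ satisfy $w\alpha_s=\alpha_r$. Then $\cT\in\Ldn s$ if and only if $w\cT\in\Ldn r$.
\end{lemma}

\begin{proof}
We use induction on $\ell(w)$, the case $w=e$ being trivial. Choose $t\in S$ with $wt<w$; then $t\neq s$. Write $w=w'u$, where $e\neq u\in\langle s,t\rangle$ and $w'$ has minimal length in its coset. If $u\alpha_s=a\alpha_s+b\alpha_t$, then $a$ and $b$ do not have opposite signs, and $\alpha_r=a\,w'\alpha_s+b\,w'\alpha_t$. Since $w'\alpha_s$ and $w'\alpha_t$ are distinct positive roots, $u\alpha_s$ must be a simple root. This forces $m=m_{st}<\infty$ and, by \eqref{eq:dihedral}, $u=r_{m-1}\cdots r_1$ with $r_0=s$ and $u\alpha_s=\alpha_{r_m}$. Apply Proposition \ref{prop:braid} to $u$ and the induction hypothesis to $w'$.
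\end{proof}

\begin{definition}
For $\cT\in\LL$ put
$$\hN(\cT):=\{w\alpha_s\mid w\in W,\ s\in S,\ w^{-1}\cT\in\Ldn s\}.$$
The \emph{inversion set} of $\cT$ is $N(\cT):=\hN(\cT)\cap\Phi^+$.
\end{definition}

By Lemma \ref{lem:wall}, membership of a root in $\hN(\cT)$ can be tested on any one of its expressions $w\alpha_s$. Since $s$ exchanges $\Lup s$ and $\Ldn s$, exactly one of $w\alpha_s$ and $ws\alpha_s=-w\alpha_s$ lies in $\hN(\cT)$. Hence
$$\hN(\cT)=\widehat{N(\cT)},\qquad\hN(w\cT)=w\hN(\cT),\qquad N(w\cT)=w\cdot N(\cT).$$

\subsection{Covers and maximal chains}
We write $\cT\lessdot\cU$ if $\cU$ covers $\cT$ in $\LL$.

\begin{lemma}\label{lem:simplecover}
If $\cT\lessdot\cU$ with $\cT\in\Lup s$ and $\cU\in\Ldn s$, then $\cU=s\cT$ and $\cK(\cT,\cU)=\cS_s$.
\end{lemma}

\begin{proof}
We have $\cT\subseteq\cU\cap\cM_s^+\subsetneq\cU$, so $\cT=\cU\cap\cM_s^+$. For a module $Q$, put $M=\Sigma_s^{-1}(Q/\soc_sQ)$ and let $f:M\to Q$ be the map of Lemma \ref{lem:refl}(2). Recall that $Q\in s\cT$ means $M\in\cT$.

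If $Q\in s\cT$, then $\im f\in\cT$ and $\coker f\in\cS_s$, so $Q\in\cU$. If $Q\in\cT$, then $f$ is surjective because $Q\in\cM_s^+$. Hence $M\in\cU\cap\cM_s^+=\cT$, that is, $Q\in s\cT$. Thus $\cT\subsetneq s\cT\subseteq\cU$, and $s\cT=\cU$.

Finally, if $Q\in\cK(\cT,\cU)$, then $M\in\cT$ and $Q\in\cT^\perp$. So $f=0$ and $Q\in\cS_s$. The inclusion $\cS_s\subseteq\cK(\cT,\cU)$ holds by assumption.
\end{proof}

\begin{proposition}\label{prop:cover}
Let $\cT\lessdot\cU$ and $\beta\in\hN(\cU)\setminus\hN(\cT)$.
\begin{enumerate}
\item The root $\beta$ is positive, $N(\cU)=N(\cT)\sqcup\{\beta\}$ and $\cU=s_\beta\cT$.
\item Write $\beta=s_1\cdots s_k\alpha_r$ as in Lemma \ref{lem:gallery}. Then
$$\cK(\cT,\cU)=\Sigma_{s_1}^{\eta_1}\cdots\Sigma_{s_k}^{\eta_k}\cS_r,$$
where $\eta_j=1$ if $\beta_j\in N(\cT)$ and $\eta_j=-1$ otherwise.
\end{enumerate}
\end{proposition}

\begin{proof}
(1) Call an ordered pair in $\LL$ \emph{adjacent} if one of its members covers the other. For a cover $\cT'\lessdot\cU'$ put
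$$D(\cT',\cU'):=\{\udim M\mid0\neq M\in\cK(\cT',\cU')\},\qquad D(\cU',\cT'):=-D(\cT',\cU').$$
We claim that each $s\in S$ preserves adjacency and that $D(s\cT',s\cU')=sD(\cT',\cU')$. If $\cT'$ and $\cU'$ both lie in $\Lup s$ or both in $\Ldn s$, this follows from Lemma \ref{lem:mut}, \eqref{eq:heart} and Lemma \ref{lem:refl}(1). Otherwise Lemma \ref{lem:simplecover} shows that $s$ exchanges $\cT'$ and $\cU'$ and that $D(\cT',\cU')\subseteq\R\alpha_s$, so the claim holds again. It therefore holds for every element of $W$.

Write $\beta=w\alpha_s$. The adjacent pair $(w^{-1}\cT,w^{-1}\cU)$ lies in $\Lup s\times\Ldn s$, so $w^{-1}\cT\lessdot w^{-1}\cU$. Lemma \ref{lem:simplecover} gives $\cU=wsw^{-1}\cT=s_\beta\cT$ and $D(\cT,\cU)\subseteq\R_{>0}\beta$. The set $D(\cT,\cU)$ is nonempty, and its elements have nonnegative coordinates. Hence $\beta$ is positive and is the only element of $\hN(\cU)\setminus\hN(\cT)$.

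(2) Apply $s_1,\dots,s_k$ in turn to the pair $(\cT,\cU)$. By (1), $\beta_j$ lies in both of $N(\cT)$, $N(\cU)$ or in neither. So just before $s_j$ is applied, the two classes both lie in $\Ldn{s_j}$ if $\eta_j=1$, and both lie in $\Lup{s_j}$ if $\eta_j=-1$. We end with a cover in $\Lup r\times\Ldn r$. The formula follows from Lemma \ref{lem:simplecover} and \eqref{eq:heart}.
\end{proof}

\begin{lemma}\label{lem:chain}
Let $\cT\subseteq\cU$, let $\mathfrak c$ be a maximal chain of the interval $[\cT,\cU]$, and let $\beta\in\hN(\cU)\setminus\hN(\cT)$. Then $\mathfrak c$ contains a cover $\cT'\lessdot\cU'$ with $\beta\in\hN(\cU')\setminus\hN(\cT')$.
\end{lemma}

\begin{proof}
Suppose first that $\beta=\alpha_s$. Let $\cT'$ be the join of $\mathfrak c\cap\Lup s$ and $\cU'$ the meet of $\mathfrak c\cap\Ldn s$. Then $\cT'\in\Lup s$, $\cU'\in\Ldn s$ and $\cT'\subseteq\cU'$. Every element of $[\cT',\cU']$ is comparable with all elements of $\mathfrak c$. It therefore lies in $\mathfrak c$, and so equals $\cT'$ or $\cU'$. This settles the case of a simple root.

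In general, write $\beta=w\alpha_r$ and use induction on $\ell(w)$. Choose $s\in S$ with $sw<w$. If $\cT$ and $\cU$ both lie in $\Lup s$ or both in $\Ldn s$, then $s$ is an isomorphism $[\cT,\cU]\to[s\cT,s\cU]$, and we apply the induction hypothesis to $s\mathfrak c$ and $s\beta$. Otherwise the first paragraph gives $\cT\subseteq\cT'\lessdot\cU'\subseteq\cU$ in $\mathfrak c$, with $\cT,\cT'\in\Lup s$ and $\cU',\cU\in\Ldn s$. The root $\beta$ enters $\hN$ at one of these three inclusions. If it enters at the middle one we are done, and for the other two the previous case applies.
\end{proof}

\begin{corollary}\label{cor:mono}
If $\cT\subseteq\cU$, then $N(\cT)\subseteq N(\cU)$. Moreover $N(0)=\emptyset$, $N(\cM)=\Phi^+$ and $N(\cS_s)=\{\alpha_s\}$.
\end{corollary}

\begin{proof}
Maximal chains exist by Zorn's lemma. So Lemma \ref{lem:chain} and Proposition \ref{prop:cover}(1) give $\hN(\cU)\setminus\hN(\cT)\subseteq\Phi^+$, and \eqref{eq:incl} applies. A positive root $\beta$ lies in exactly one of $N(\cT)$ and $N(s_\beta\cT)$. By monotonicity it lies in $N(\cM)$ and not in $N(0)$. Finally $\cS_s=s0$, so $N(\cS_s)=s\cdot\emptyset=\{\alpha_s\}$.
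\end{proof}

\begin{proposition}\label{prop:order}
Let $\mathfrak c$ be a chain in $\LL$. There is a reflection order having every $N(\cT)$, $\cT\in\mathfrak c$, as an initial section. In particular, $N(\cT)$ is biclosed for every $\cT\in\LL$.
\end{proposition}

\begin{proof}
We may assume that $\mathfrak c$ is maximal. By Lemma \ref{lem:chain} and Proposition \ref{prop:cover}, for each $\beta\in\Phi^+$ it contains a cover $\cT_\beta\lessdot\cU_\beta$ with $N(\cU_\beta)=N(\cT_\beta)\sqcup\{\beta\}$. Distinct roots give distinct covers. Let $\prec$ order the positive roots by the position of their covers in $\mathfrak c$. Then every $N(\cT)$ with $\cT\in\mathfrak c$ is downward closed, and $N(\cT_\beta)=\{\gamma\mid\gamma\prec\beta\}$.

The sets $\hN(\cT_\beta)$ and $\hN(\cU_\beta)=s_\beta\hN(\cT_\beta)$ agree outside $\{\pm\beta\}$. Hence
\begin{equation}\label{eq:sym}
\gamma\in\hN(\cT_\beta)\iff s_\beta\gamma\in\hN(\cT_\beta)\qquad\text{for }\gamma\in\Phi\setminus\{\pm\beta\}.
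\end{equation}
Let $L$ be a line. For $\beta$ interior to $L$, \eqref{eq:sym} and (D3) show that $\beta^-\prec\beta$ if and only if $\beta\prec\beta^+$. If $L$ is finite, then $\prec$ is therefore a natural order on $L$.

If $L$ is infinite, we learn that each of the sequences $(\gamma_j)$ and $(\gamma'_j)$ is monotone. By \eqref{eq:sym} and (D4), $\gamma'_k\prec\gamma_j$ if and only if $\gamma_{2j+k-1}\prec\gamma_j$. So $(\gamma_j)$ lies entirely before $(\gamma'_k)$ if it is increasing, and entirely after $(\gamma'_k)$ if it is decreasing. The same holds with the two sequences exchanged. Thus one sequence is increasing and comes first, and the other is decreasing. Again $\prec$ is a natural order on $L$.
\end{proof}

\subsection{Joins}
The next statement is the key point of the paper.

\begin{proposition}\label{prop:join}
For any family $(\cT_i)_{i\in I}$ in $\LL$ we have
$$N\Bigl(\bigvee_i\cT_i\Bigr)=\cl\Bigl(\bigcup_iN(\cT_i)\Bigr).$$
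\end{proposition}

\begin{proof}
We may assume $I\neq\emptyset$. Put $\cT=\bigvee_i\cT_i$. The set $N(\cT)$ is closed and contains every $N(\cT_i)$, which gives one inclusion. For the other, let $\beta\in N(\cT)$ lie in no $N(\cT_i)$. We claim that $\beta$ is interior to a line whose two ends lie in $N(\cT)$. By (D1), the height of each end is then smaller than that of $\beta$ by at least $1$, and the proposition follows by induction on the integer part of the height.

Suppose that the claim fails. For each line $L$ to which $\beta$ is interior, choose an end $\gamma_L\notin N(\cT)$. For each $i$, Lemma \ref{lem:chain} and Proposition \ref{prop:cover}(1) provide
$$\cT_i\subseteq\cT'_i\lessdot\cU'_i\subseteq\cT\quad\text{with}\quad N(\cU'_i)=N(\cT'_i)\sqcup\{\beta\}.$$
These two inversion sets are biclosed. By Lemma \ref{lem:flip}(1), $N(\cT'_i)\cap L$ consists of the roots of $L$ on one side of $\beta$. Since $N(\cT_i')\subseteq N(\cT)$, it is the side not containing $\gamma_L$. In particular $N(\cT'_i)\cap L$ does not depend on $i$.

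Fix an expression of $\beta$ as in Lemma \ref{lem:gallery}. Each $\beta_j$ lies on one of the lines $L$, so the exponents $\eta_j$ in Proposition \ref{prop:cover}(2) are the same for all the covers $\cT'_i\lessdot\cU'_i$. Hence the nonzero class $\cK:=\cK(\cT'_i,\cU'_i)$ does not depend on $i$. Now $\cK\subseteq(\cT'_i)^\perp\subseteq\cT_i^\perp$ for every $i$, so $\cK\subseteq\cT^\perp$ by \eqref{eq:join}. But also $\cK\subseteq\cU'_i\subseteq\cT$. This forces $\cK=0$, a contradiction.
\end{proof}

\subsection{Proof of Dyer's conjectures on biclosed sets}

\begin{proposition}\label{prop:surj}
For $A\in\Bic$, let $\cT_A$ be the join of all $\cT\in\LL$ with $N(\cT)\subseteq A$. Then $N(\cT_A)=A$.
\end{proposition}

\begin{proof}
Put $B=N(\cT_A)$. As $A$ is closed, Proposition \ref{prop:join} gives $B\subseteq A$. Suppose that $B\neq A$, and choose $w$ of minimal length such that $w\alpha_s\in A\setminus B$ for some $s\in S$. Every root in $N(w)$ has the form $u\alpha_t$ with $\ell(u)<\ell(w)$. So $N(w)$ does not meet $A\setminus B$, that is, $w^{-1}(A\setminus B)\subseteq\Phi^+$. By \eqref{eq:incl}, the biclosed sets $A'=w^{-1}\cdot A$ and $B'=w^{-1}\cdot B$ satisfy
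$$B'\subseteq A',\qquad\alpha_s\in A'\setminus B'=w^{-1}(A\setminus B).$$

Let $\cU=(w^{-1}\cT_A)\vee\cS_s$. By Proposition \ref{prop:join} and Corollary \ref{cor:mono}, we have $N(\cU)=\cl(B'\cup\{\alpha_s\})\subseteq A'$. Consequently
$$\widehat A\setminus\hN(w\cU)=w\bigl(A'\setminus N(\cU)\bigr)\subseteq w(A'\setminus B')\subseteq\Phi^+.$$
By \eqref{eq:incl} we get $N(w\cU)\subseteq A$. Hence $w\cU\subseteq\cT_A$ and $N(w\cU)\subseteq B$. This is absurd, since $w\alpha_s\in N(w\cU)$.
\end{proof}

\begin{theorem}\label{thm:dyer}
\begin{enumerate}
\item Every chain in $\Bic$ consists of initial sections of a single reflection order. In particular, the biclosed sets are exactly the initial sections of reflection orders.
\item The poset $\Bic$ is a complete lattice, with $\bigvee_iA_i=\cl(\bigcup_iA_i)$.
\end{enumerate}
\end{theorem}

\begin{proof}
The map $A\mapsto\cT_A$ preserves inclusions, so (1) follows from Propositions \ref{prop:surj} and \ref{prop:order}. By Proposition \ref{prop:join}, $\cl(\bigcup_iA_i)=N(\bigvee_i\cT_{A_i})$. This set is biclosed, and so it is the least upper bound of the $A_i$. Meets are obtained by taking complements.
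\end{proof}

\section{Linearity of Mikado braids}\label{sec:lin}

We now deduce Theorems \ref{thm:A} and \ref{thm:B}. The only result needed from Sections \ref{sec:tors} and \ref{sec:inv} is Theorem \ref{thm:dyer}(1). Our conventions are those of \cite{G}.

\subsection{Mikado braids}
Let $\Br$ be the Artin--Tits group of $(W,S)$, with generators $\bs$ for $s\in S$. For $A\in\Bic$ and a reduced expression $x=s_1\cdots s_k$, put
\begin{equation}\label{eq:mikado}
x_A:=\bs_1^{\varepsilon_1}\cdots\bs_k^{\varepsilon_k},\qquad\varepsilon_i=\begin{cases}-1&\text{if }s_k\cdots s_{i+1}\alpha_{s_i}\in\widehat A,\\ 1&\text{otherwise.}\end{cases}
\end{equation}
Dyer showed that $x_A$ does not depend on the reduced expression (\cite[Lemma 9.1]{Dyernil}, see also \cite[Lemma 3.3]{G}). The roots in \eqref{eq:mikado} are the elements of $N(x^{-1})$, so $x_A$ depends on $A$ only through $A\cap N(x^{-1})$. The sum of the exponents is $\ell_A(x):=\ell(x)-2|A\cap N(x^{-1})|$.

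\begin{lemma}\label{lem:delete}
Let $A$ and $A'=A\sqcup\{\beta\}$ be biclosed, and let $\beta\in N(x^{-1})$. There exist $a,b\in\Br$ and $s\in S$ such that
$$x_A=a\bs b,\qquad x_{A'}=a\bs^{-1}b,\qquad(xs_\beta)_A=ab.$$
\end{lemma}

\begin{proof}
We first note that \eqref{eq:mikado} remains valid for expressions which are not reduced. It suffices to check that $(sw)_A=\bs^\varepsilon w_A$ for all $w\in W$ and $s\in S$, where $\varepsilon=-1$ if $w^{-1}\alpha_s\in\widehat A$ and $\varepsilon=1$ otherwise. If $sw>w$ this is the definition. If $sw<w$, apply the definition to $s(sw)$ and use $(sw)^{-1}\alpha_s=-w^{-1}\alpha_s$.

Now let $x=s_1\cdots s_k$ be reduced, put $\delta_i=s_k\cdots s_{i+1}\alpha_{s_i}$, and let $\beta=\delta_j$. Let $a$ and $b$ be the parts of the product \eqref{eq:mikado} before and after the $j$-th letter, and let $s=s_j$. The first two formulas are clear. Deleting $s_j$ gives an expression of $xs_\beta$, whose roots are $s_\beta\delta_i$ for $i<j$ and $\delta_i$ for $i>j$. By Lemma \ref{lem:flip}(2) the exponents of the remaining letters are unchanged, which is the third formula.
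\end{proof}

\subsection{Rouquier complexes}
The Hecke algebra is normalized by $T_s^2=(v^{-2}-1)T_s+v^{-2}$, and $H_w:=v^{\ell(w)}T_w$. The Kazhdan--Lusztig elements are the bar-invariant elements
$$C'_w\in H_w+\sum_{y<w}v\Z[v]H_y,\qquad C_w\in H_w+\sum_{y<w}v^{-1}\Z[v^{-1}]H_y.$$

Let $\cB$ be the category of Soergel bimodules for a reflection faithful realization as in \cite[\S3.1]{EW}. The polynomial ring $R$ is generated in degree $2$, we set $M(i)_j=M_{i+j}$, and tensor products over $R$ are written by juxtaposition. The category $\cB$ is Krull--Schmidt, with indecomposable objects $B_w(i)$, and $B_s=R\otimes_{R^s}R(1)$. The summands of $B_{s_1}\cdots B_{s_k}$ are indexed by products of subwords of $s_1\cdots s_k$. If this word is a reduced expression of $w$, then exactly one summand is indexed by $w$, namely $B_w$ \cite{S}. The split Grothendieck ring of $\cB$ is $\cH$, and the class of $B_w(i)$ is $v^iC'_w$ \cite{S,EW}.

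In the bounded homotopy category $K^b(\cB)$ we write ${}^iF$ for the term of $F$ in degree $i$, with ${}^i(F[1])={}^{i+1}F$. Consider the complexes
$$F_{\bs}=\bigl(B_s\to R(1)\bigr),\qquad F_{\bs^{-1}}=\bigl(R(-1)\to B_s\bigr),$$
with $B_s$ in degree $0$. Rouquier \cite{Rouq} showed that their products define, up to isomorphism in $K^b(\cB)$, a complex $F_b$ for every $b\in\Br$, with $F_{ab}\cong F_aF_b$.

Every bounded complex is the direct sum of a \emph{minimal} complex, which is unique up to isomorphism, and of shifted cones of identity maps \cite[\S6.1]{EW}. Let $K^{\leq0}$ (resp.\ $K^{\geq0}$) be the class of complexes whose minimal complex has in each degree $i$ only summands $B_z(k)$ with $k\geq i$ (resp.\ $k\leq i$). A complex is \emph{linear} if it lies in $K^{\leq0}\cap K^{\geq0}$.

Both classes are closed under extensions. Indeed, take a distinguished triangle $F'\to F\to F''\to F'[1]$ with $F'$ and $F''$ minimal. Then $F$ is isomorphic to a complex with terms ${}^iF'\oplus{}^iF''$, and its minimal complex is a summand of that one.

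We shall use the following result. The first case is \cite[Theorem 6.9]{EW}, and the second is its dual \cite[Proposition 6.5]{G}.

\begin{theorem}[Elias--Williamson, Gobet]\label{thm:EW}
For every $x\in W$, the complexes $F_{x_\emptyset}$ and $F_{x_{\Phi^+}}$ are linear.
\end{theorem}

\subsection{Proof of linearity}

\begin{lemma}\label{lem:skein}
Let $a,b\in\Br$ and $s\in S$, and assume that $F_{ab}$ is linear.
\begin{enumerate}
\item If $F_{a\bs b}\in K^{\leq0}$, then $F_{a\bs^{-1}b}\in K^{\leq0}$.
\item If $F_{a\bs^{-1}b}\in K^{\geq0}$, then $F_{a\bs b}\in K^{\geq0}$.
\end{enumerate}
\end{lemma}

\begin{proof}
Put $G=F_aB_sF_b$. The definition of $F_{\bs^{\pm1}}$ gives distinguished triangles
$$F_{a\bs b}\to G\to F_{ab}(1)\xrightarrow{[1]},\qquad F_{ab}(-1)\to G\to F_{a\bs^{-1}b}\xrightarrow{[1]}.$$
The complexes $F_{ab}(1)$ and $F_{ab}(-1)[1]$ lie in $K^{\leq0}$. In case (1), the first triangle therefore gives $G\in K^{\leq0}$, and the second gives $F_{a\bs^{-1}b}\in K^{\leq0}$. Likewise $F_{ab}(-1)$ and $F_{ab}(1)[-1]$ lie in $K^{\geq0}$. In case (2), the second triangle gives $G\in K^{\geq0}$, and the first gives $F_{a\bs b}\in K^{\geq0}$.
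\end{proof}

\begin{theorem}\label{thm:lin}
Let $x\in W$ and $A\in\Bic$, and let $F$ be the minimal complex of $F_{x_A}$. There are integers $m_{z,i}\geq0$ such that
$${}^iF\cong\bigoplus_{z\leq x}B_z(i)^{\oplus m_{z,i}}\qquad\text{for all }i\in\Z.$$
We have $m_{x,0}=1$ and $m_{x,i}=0$ for $i\neq0$. Moreover, $m_{z,i}=0$ unless $i\equiv\ell(x)-\ell(z)\pmod2$.
\end{theorem}

\begin{proof}
We prove linearity by induction on $n=\ell(x)$, for all $A$ at once. The case $n=0$ is trivial. By Theorem \ref{thm:dyer}(1), $A$ is an initial section of a reflection order $\prec$. Let $\beta_1\prec\dots\prec\beta_n$ be the elements of $N(x^{-1})$. Consider the biclosed sets
$$A_j=\{\gamma\in\Phi^+\mid\gamma\prec\beta_j\},\qquad A'_j=A_j\sqcup\{\beta_j\},$$
and put $b_0=x_\emptyset$ and $b_j=x_{A'_j}$ for $1\leq j\leq n$. Comparing intersections with $N(x^{-1})$, we see that $b_{j-1}=x_{A_j}$, that $b_n=x_{\Phi^+}$, and that $x_A$ is one of $b_0,\dots,b_n$.

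For each $j$, Lemma \ref{lem:delete} gives $b_{j-1}=a\bs b$ and $b_j=a\bs^{-1}b$, with $ab=(xs_{\beta_j})_{A_j}$. As $\ell(xs_{\beta_j})<n$, the complex $F_{ab}$ is linear by induction. Lemma \ref{lem:skein} now yields
$$F_{b_{j-1}}\in K^{\leq0}\Longrightarrow F_{b_j}\in K^{\leq0},\qquad F_{b_j}\in K^{\geq0}\Longrightarrow F_{b_{j-1}}\in K^{\geq0}.$$
The complexes $F_{b_0}$ and $F_{b_n}$ are linear by Theorem \ref{thm:EW}. Hence all the $F_{b_j}$ are linear, and so is $F_{x_A}$.

For the remaining claims, let $\widetilde F$ be the tensor product of the complexes $F_{\bs_i^{\varepsilon_i}}$ along a reduced expression of $x$. Its terms are sums of shifted products of the $B_{s_i}$ over subwords. The full word occurs once, unshifted and in degree $0$. So $\widetilde F$ contains one summand $B_x$, in degree $0$, and all its other summands are indexed by elements $z<x$. A summand which occurs only once cannot belong to the cone of an identity map, so $B_x$ survives in $F$.

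Finally, $B_s$ and $R(\pm1)$ are concentrated in odd internal degrees. Thus all terms of $\widetilde F$ are concentrated in internal degrees congruent to $\ell(x)$ modulo $2$. For the same reason, $B_z(i)$ is concentrated in internal degrees congruent to $\ell(z)+i$. This gives the parity condition.
\end{proof}

\subsection{Proof of inverse positivity}
Recall that $T_{x,A}$ is the image of $x_A$ under $\bs\mapsto T_s$. The element $H_{x,A}:=v^{\ell_A(x)}T_{x,A}$ is its image under $\bs\mapsto H_s$.

\begin{theorem}\label{thm:pos}
Let $x\in W$ and $A\in\Bic$. With the multiplicities $m_{z,i}$ of Theorem \ref{thm:lin}, we have
$$T_{x,A}=v^{-\ell_A(x)}\sum_{z\leq x}\Bigl(\sum_{i\in\Z}m_{z,i}v^{-i}\Bigr)C_z.$$
In particular, $T_{x,A}\in\sum_{z\in W}\Z_{\geq0}[v^{\pm1}]\,C_z$.
\end{theorem}

\begin{proof}
The Euler characteristic $K^b(\cB)\to\cH$ is multiplicative. It sends $F_{\bs}$ to $C'_s-v=H_s$, and $F_{\bs^{-1}}$ to $C'_s-v^{-1}=H_s^{-1}$. By Theorem \ref{thm:lin},
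$$H_{x,A}=\sum_{z,i}(-1)^im_{z,i}v^iC'_z=\sum_{z,i}(-1)^{\ell(x)-\ell(z)}m_{z,i}v^iC'_z.$$
Now apply the ring involution of $\cH$ given by $v\mapsto v^{-1}$ and $H_s\mapsto-H_s$. It sends $H_{x,A}$ to $(-1)^{\ell(x)}H_{x,A}$, and $C'_z$ to $(-1)^{\ell(z)}C_z$ \cite[\S7.9]{Humph}. The formula follows.
\end{proof}

Theorem \ref{thm:dyer} also allows us to compare two twisted standard bases. The recursion below is the one underlying Dyer's formula for $R$-polynomials in terms of reflection orders \cite{Dyershell}.

\begin{corollary}
If $B\subseteq A$ are biclosed and $x\in W$, then
$$H_{x,A}\in\sum_{y\leq x}\Z_{\geq0}[v-v^{-1}]\,H_{y,B}.$$
\end{corollary}

\begin{proof}
Choose a reflection order having both $B$ and $A$ as initial sections, and define $\beta_j$ and $A_j$ as in the proof of Theorem \ref{thm:lin}. Since $H_s^{-1}=H_s+(v-v^{-1})$, Lemma \ref{lem:delete} gives
$$H_{x,A}=H_{x,B}+(v-v^{-1})\sum_{j:\ \beta_j\in A\setminus B}H_{xs_{\beta_j},A_j}.$$
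In each term of the sum we have $B\subseteq A_j$ and $xs_{\beta_j}<x$. We conclude by induction on $\ell(x)$.
\end{proof}

\begin{remark}
Theorem \ref{thm:pos} does not extend to arbitrary choices of exponents on a reduced word. If $m_{st}\geq3$, the coefficient of $C_s$ in
$$H_sH_t^{-1}H_s=(C_s+v^{-1})(C_t+v)(C_s+v^{-1})$$
is $2-v^2$. The three roots of the word $\bs\bt^{-1}\bs$ lie on a line, and no biclosed set contains the middle one without containing one of the other two.
\end{remark}

\begin{thebibliography}{99}

\bibitem{Rank3} G.~Barkley, C.~Defant, P.~Hersh, J.~McCammond, T.~McConville and D.~E.~Speyer, \emph{Extended weak order in all rank three Coxeter groups}, arXiv:2610.38849.

\bibitem{BS} G.~Barkley and D.~E.~Speyer, \emph{Affine extended weak order is a lattice}, arXiv:2311.05737.

\bibitem{BCZ} E.~Barnard, A.~Carroll and S.~Zhu, \emph{Minimal inclusions of torsion classes}, arXiv:1710.08837.

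\bibitem{BK} P.~Baumann and J.~Kamnitzer, \emph{Preprojective algebras and MV polytopes}, Represent. Theory \textbf{16} (2012), 152--188.

\bibitem{BB} A.~Bj\"orner and F.~Brenti, \emph{Combinatorics of Coxeter groups}, Graduate Texts in Mathematics 231, Springer, 2005.

\bibitem{DST} W.~Dana, D.~E.~Speyer and H.~Thomas, \emph{Shard modules}, arXiv:2303.16332.

\bibitem{DIRRT} L.~Demonet, O.~Iyama, N.~Reading, I.~Reiten and H.~Thomas, \emph{Lattice theory of torsion classes: beyond $\tau$-tilting theory}, arXiv:1711.01785.

\bibitem{DG} F.~Digne and T.~Gobet, \emph{Dual braid monoids, Mikado braids and positivity in Hecke algebras}, arXiv:1508.06817.

\bibitem{DyerBru} M.~Dyer, \emph{On the ``Bruhat graph'' of a Coxeter system}, Compositio Math. \textbf{78} (1991), 185--191.

\bibitem{Dyershell} M.~Dyer, \emph{Hecke algebras and shellings of Bruhat intervals}, Compositio Math. \textbf{89} (1993), 91--115.

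\bibitem{Dyernil} M.~Dyer, \emph{Modules for the dual nil Hecke ring}, preprint.

\bibitem{Dyerweak} M.~Dyer, \emph{On the weak order of Coxeter groups}, Canad. J. Math. \textbf{71} (2019), 299--336.

\bibitem{DL} M.~Dyer and G.~I.~Lehrer, \emph{On positivity in Hecke algebras}, Geom. Dedicata \textbf{35} (1990), 115--125.

\bibitem{EW} B.~Elias and G.~Williamson, \emph{The Hodge theory of Soergel bimodules}, Ann. of Math. \textbf{180} (2014), 1089--1136.

\bibitem{EGNO} P.~Etingof, S.~Gelaki, D.~Nikshych and V.~Ostrik, \emph{Tensor categories}, Mathematical Surveys and Monographs 205, Amer. Math. Soc., 2015.

\bibitem{G} T.~Gobet, \emph{Twisted filtrations of Soergel bimodules and linear Rouquier complexes}, arXiv:1601.00339. Numbering refers to the version of January 2016.

\bibitem{Heng} E.~Heng, \emph{Coxeter quiver representations in fusion categories and Gabriel's theorem}, arXiv:2302.01866.

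\bibitem{HL} E.~Heng and A.~M.~Licata, \emph{Stability conditions and Artin--Tits groups}, arXiv:2412.15919.

\bibitem{Humph} J.~E.~Humphreys, \emph{Reflection groups and Coxeter groups}, Cambridge University Press, 1990.

\bibitem{KL} D.~Kazhdan and G.~Lusztig, \emph{Representations of Coxeter groups and Hecke algebras}, Invent. Math. \textbf{53} (1979), 165--184.

\bibitem{Miz} Y.~Mizuno, \emph{Classifying $\tau$-tilting modules over preprojective algebras of Dynkin type}, Math. Z. \textbf{277} (2014), 665--690.

\bibitem{Rouq} R.~Rouquier, \emph{Categorification of $\mathfrak{sl}_2$ and braid groups}, Contemp. Math. \textbf{406} (2006), 137--167.

\bibitem{S} W.~Soergel, \emph{Kazhdan-Lusztig-Polynome und unzerlegbare Bimoduln \"uber Polynomringen}, J. Inst. Math. Jussieu \textbf{6} (2007), 501--525.

\end{thebibliography}

\end{document}
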